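\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[On diffeomorphisms between Fr\'echet manifolds]{On diffeomorphisms
between homotopy equivalent Fr\'echet manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two homotopy equivalent smooth manifolds modeled on the
Fr\'echet space $s\cong C^\infty(S^1)$ are diffeomorphic. In particular, every
separable manifold of this kind, such as a manifold of smooth mappings or a
diffeomorphism group, is diffeomorphic to an open subset of $s$, and its
topologically negligible closed subsets are smoothly negligible.
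\end{abstract}

\maketitle

\section[Introduction]{Introduction, main results and preliminaries}

A closed subset $K$ of a smooth manifold $M$ is called smoothly negligible when
$M\setminus K$ is diffeomorphic to $M$. This can only happen if $M\setminus K$
has the homotopy type of $M$. The problem of recognizing negligible sets is thus
part of a larger one: for which model spaces are any two homotopy equivalent
manifolds diffeomorphic?

Both problems go back to Klee \cite{K}, who deleted compact sets from Hilbert
space by homeomorphisms. Bessaga \cite{Be} deleted a point by a diffeomorphism,
and West \cite{W} removed closed locally compact sets from Hilbert manifolds.
Bessaga's theorem is one of the tools with which Burghelea and Kuiper
\cite{BK}, Moulis \cite{Mo}, and Eells and Elworthy \cite{EE} proved the
fundamental theorem of the subject: homotopy equivalent separable Hilbert
manifolds are diffeomorphic.

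Much of the later work has aimed at going beyond Hilbert space. The
classification was extended to parallelizable manifolds modeled on Banach spaces
with a Schauder basis and smooth partitions of unity \cite{EE, El}. Compact sets
were shown to be negligible under weaker and weaker assumptions on the norm
\cite{Do, AD}. Azagra and Montesinos \cite{AM} dispensed with smooth norms, and
deleted weakly compact sets from every infinite-dimensional Banach space with
smooth partitions of unity. See \cite{ADG} for more recent deleting theorems.

The manifolds most often met in geometry, however, are not Banach manifolds.
Smooth loop spaces, spaces of embeddings or of Riemannian metrics, and
diffeomorphism groups of closed manifolds are all modeled on the Fr\'echet space
$$
s=\Big\{x\in\R^{\mathbb N} : \sum_n n^k|x_n|<\infty \textrm{ for all } k\Big\}.
$$
Their topological classification is well understood: by the Anderson--Kadec
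theorem $s$ is homeomorphic to $\ell_2$ (see \cite{BP}), so Henderson's theory
\cite{He} applies to them. The smooth theory, on the other hand, rests on the
inverse function theorem and on flows of vector fields, and both fail in $s$.
The Nash--Moser theorem restores the former only for tame mappings satisfying
additional hypotheses \cite{Ha}. As far as we know, the smooth classification
has not been obtained for any non-normable Fr\'echet space.

In this paper we show that it holds for $s$, with no assumption at all on the
atlas.

\begin{thm}\label{main}
Let $M$ and $N$ be smooth manifolds modeled on $s$. If $M$ and $N$ are homotopy
equivalent, then they are diffeomorphic.
\end{thm}

We will prove that all such manifolds are parallelizable, and then apply a more
general result. Call an infinite-dimensional Fr\'echet space $E$
{\em admissible} if every neighborhood of $0$ contains the support of a nonzero
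smooth real function and, in addition, either $E$ has a Schauder basis and a
continuous norm, or $E$ is a separable Banach space. The first requirement is
automatic for nuclear spaces, whose topology is defined by Hilbertian seminorms.
So $s$, and the spaces of holomorphic functions on a disc or on $\mathbb C^n$,
are admissible.

\begin{thm}\label{general}
Let $M$ and $N$ be parallelizable smooth manifolds modeled on an admissible
space $E$. If $M$ and $N$ are homotopy equivalent, then they are diffeomorphic.
\end{thm}

For Banach spaces with a basis this is the classical theorem quoted above. Note
that open subsets of $E$ and Lie groups are always parallelizable.

\begin{cor}\label{negligible}
Let $M$ be a separable manifold which either is modeled on $E=s$, or is
parallelizable and modeled on an admissible space $E$. Then:
\begin{enumerate}
\item $M$ is diffeomorphic to an open subset of $E$, and to $E$ itself if $M$ is
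contractible;
\item a closed set $K\subset M$ is smoothly negligible if and only if
$M\setminus K$ is homotopy equivalent to $M$. In particular, every closed
$\sigma$-compact set is smoothly negligible.
\end{enumerate}
\end{cor}

\begin{cor}\label{mappings}
Let $\Sigma$ be a closed manifold and $W$ a connected manifold, both of finite
positive dimension. Every open subset of $C^\infty(\Sigma,W)$ is diffeomorphic
to an open subset of $s$, and is determined up to diffeomorphism by its homotopy
type. For instance, $\operatorname{Diff}(S^3)$ is diffeomorphic to
$O(4)\times s$.
\end{cor}

We should point out that the theorems only assert the existence of a
diffeomorphism. We do not prescribe its homotopy class, nor, in Corollary
\ref{negligible}(2), its support.

Let us now fix our terminology. {\em Smooth} means that all iterated directional
derivatives exist and are jointly continuous. On Fr\'echet spaces this is the
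same notion as in \cite{KM}. Manifolds are Hausdorff and paracompact, hence
metrizable with second countable components. When the model is admissible they
have smooth partitions of unity \cite[Section 16]{KM}. A {\em parallelization}
of $M$ is a family of linear isomorphisms $\theta_x:T_xM\to E$ which defines a
diffeomorphism of $TM$ onto $M\times E$.

From now on $E$ is admissible. We fix an increasing sequence of {\em norms}
$\|\cdot\|_k$ defining its topology, and subspaces $E_1\subset E_2\subset\cdots$
with $\dim E_n=n$ and dense union. We write $d_{n,k}(x)$ for the
$\|\cdot\|_k$-distance from $x$ to $E_n$. These choices can be made so that
there are smooth maps $\pi_n:E\setminus E_n\to E_n$ with
\begin{equation}\label{approx}
\|x-\pi_n(x)\|_k\leq 2\,d_{n,k}(x)\quad\textrm{ for all } n,\ k \textrm{ and }
x\notin E_n.
\end{equation}
Indeed, if $E$ has a basis, let $\pi_n$ be the basis projections, and replace
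each norm by $\sup_n\|\pi_nx\|_k$. If $E$ is a Banach space, take all the norms
equal. Then the strict form of (\ref{approx}) is satisfied near each point by a
constant map, and these constants can be patched by a partition of unity.

We will only invert maps and solve differential equations in situations which
are finite-dimensional.

\begin{fact}\label{calculus}
Let $Y$ be a finite-dimensional subspace of a Fr\'echet space $X$.
\begin{enumerate}
\item If $H$ is smooth near $x_0\in X$, $H(x)-x\in Y$ for all $x$, and $DH(x_0)$
is injective, then $H$ is a local diffeomorphism at $x_0$.
\item Consider an equation $x'=c(x)x+a(t,x,y)$ or $x'=y+a(t,x,y)$, where
$y\in X$ is a parameter, $c$ is smooth and real valued, and $a$ is smooth with
values in $Y$. Its maximal solutions exist and are unique, and they define a
smooth map of $(t,x(0),y)$ on an open set.
\end{enumerate}
\end{fact}

In (1) one solves for the $Y$-component of $x$. In (2) the solutions have the
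form $\mu(t)x(0)+z(t)$ or $x(0)+ty+z(t)$, with $\mu(t)\in\R$ and $z(t)\in Y$. So
these are the finite-dimensional inverse function and existence theorems with a
parameter in a Fr\'echet space; see \cite{Gl} and \cite{GN}. As usual, (2)
passes to vector fields on a manifold which have this form in a chart around
each point. An integral curve of such a field which stays in a compact set can
be continued indefinitely.

We end these preliminaries with a notion adapted from Elworthy and Tromba
\cite{ET}. A {\em layer structure} on $M$ consists of a smooth map $f:M\to E$
and a parallelization $\theta$ with the following property: around each point
there are a chart $\chi$ and an integer $n$ such that $\chi-f$ and $\theta-Df$
take their values in $E_n$. Let $O_n$ be the open set of points at which this
holds for the integer $n$. The sets $O_n$ increase and cover $M$. The
{\em slice}
$$
M_n=\{x\in O_n : f(x)\in E_n\}
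$$
is given by $\chi^{-1}(E_n)$ in the above charts. Thus it is an $n$-dimensional
submanifold, $M_n\subset M_{n+1}$, and $\theta$ identifies each tangent space of
$M_n$ with $E_n$.

Choose a continuous linear projection $Q_n$ of $E$ with kernel $E_n$, and call
its range $E^n$. For $p\in M_n$ and $y\in E^n$, let $\tau_n(p,y)$ be the value
at time $1$, when it exists, of the solution in $O_n$ of $x'=\theta_x^{-1}y$,
$x(0)=p$. Fact \ref{calculus}(2) applies to this equation, and
$$
Q_nf(\tau_n(p,y))=y.
$$
By running the equation backwards we see that $\tau_n$ is a diffeomorphism from
an open neighborhood of $M_n\times\{0\}$ in $M_n\times E^n$ onto an open set
$T_n\supset M_n$. We call $T_n$ the {\em tube} around $M_n$. It deformation
retracts onto $M_n$ through the maps $\tau_n(p,y)\mapsto\tau_n(p,ty)$.

\medskip

\section[Proof]{Proof of the main result}

The outline of the proof is the classical one. We exhaust the manifolds by sets
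which can be compressed towards finite-dimensional slices, as in
\cite{Mu, EE, El}, and we match the two exhaustions by a back and forth argument
in the manner of Mazur \cite{Ma}. In Banach spaces the slices come from the
inverse function theorem, the exhaustion from a complete Finsler metric, and the
parallelization from a theorem such as Kuiper's \cite{Ku}. Each of these three
steps has to be replaced.

We will interpolate between charts by rescaling, an operation whose inverse is
explicit. We will build the exhaustion from pieces each of which involves only
one of the norms of $E$, and compress it along rays at a variable speed, much as
radially bounded bodies are compressed in \cite{AM}. Finally, we will obtain the
parallelization from the rapid decay of the elements of $s$.

The first Proposition isolates what is needed to construct the diffeomorphism.

\begin{prop}\label{construction}
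Let $M$ be a manifold with a layer structure $(f,\theta)$. Assume that there are
closed sets $A_j\subset M$ and integers $n_1<n_2<\cdots$ such that, with
$K_j=A_j\cap M_{n_j}$, the following conditions hold for every $j$:
\begin{enumerate}
\item[(A1)] $A_j\subset O_{n_j}\cap\inte A_{j+1}$, and $\bigcup_jA_j=M$;
\item[(A2)] if $(x_m)\subset A_j$ and $f(x_m)$ converges modulo some
finite-dimensional subspace of $E$, then $(x_m)$ has a convergent subsequence
(in particular, $K_j$ is compact);
\item[(A3)] for every neighborhood $O$ of $K_j$ there is a diffeomorphism
$\alpha$ of $M$ with $\alpha(A_j)\subset O$ which is homotopic to the identity,
and is the identity near $K_j$ and outside $A_{j+1}$.
\end{enumerate}
Assume that $N$ carries data $f'$, $\theta'$, $A'_j$, $n'_j$, $K'_j$ of the same
kind. If $M$ and $N$ are homotopy equivalent, then they are diffeomorphic.
\end{prop}

We say that a subset of $M$ is {\em confined} if it lies in some $A_j$. By (A1),
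compact sets have confined neighborhoods. The diffeomorphisms of $M$ which are
the identity outside a confined set form a group $\mathcal G(M)$, and they
preserve confined sets.

Let $K$ be a compact subset of a slice of $M$, and let $e$ be a diffeomorphism
from an open neighborhood of $K$ onto an open subset of $N$. Suppose that, for
some $l$,
\begin{equation}\label{layer}
f'\circ e-f\ \textrm{ takes values in } E_l \textrm{ near } K.
\end{equation}
If $l$ is large enough, then $K\subset M_l$ and $e(K)\subset N_l$. Moreover, for
$p\in K$ the operator $\theta'_{e(p)}De(p)\theta_p^{-1}$ preserves $E_l$ and
induces the identity on $E/E_l$. We say that $e$ is {\em framed along $K$} if,
for some such $l$, the resulting map $K\to GL(E_l)$ is homotopic to the constant
$I$. The same then holds for all larger $l$, since the larger matrices are block
triangular with an identity block. By the chain rule, if $e$ is framed along $K$
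and $e'$ is framed along a set containing $e(K)$, then $e'e$ is framed along
$K$.

The proof of Proposition \ref{construction} requires two lemmas. They rely on
standard finite-dimensional topology \cite{Hi}: the theorems on tubular
neighborhoods and on extension of isotopies, and Whitney's theorem. The latter
says that, when $l\geq 2n+2$, every map from a compact $n$-manifold into an
$l$-manifold is homotopic to an embedding, and homotopic embeddings are
isotopic.

\begin{lem}[Existence]\label{existence}
Let $K\subset M_n$ be compact and $F:M\to N$ continuous. There is a map $e$,
framed along $K$, such that $e|_K$ is homotopic to $F|_K$.
\end{lem}
\begin{proof}
Take a compact $n$-manifold with boundary $V\subset M_n$ containing $K$ in its
interior. Choose $i$ so that $F(V)\subset A'_i$ and $l:=n'_i\geq 2n+2$. By (A3),
$F|_V$ is homotopic to a map into the tube around $N_l$. Hence it is homotopic
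to a map into $N_l$, and then to an embedding $\iota:V\to N_l$.

Read through $\theta$ and $\theta'$, the derivative of $\iota$ is a map from $V$
into the space of linear injections $E_n\to E_l$. This space is
$(l-n-1)$-connected, so the map is homotopic to the constant inclusion. By
lifting the homotopy we see that $D\iota$ is the restriction to $E_n$ of a
smooth map $L:V\to GL(E_l)$ homotopic to $I$.

The map $L$ induces an isomorphism between the normal bundles of $V$ in $M_l$
and of $\iota(V)$ in $N_l$. Through tubular neighborhoods, this gives a
diffeomorphism $e_0$ from a neighborhood of $K$ in $M_l$ onto an open subset of
$N_l$, which agrees with $\iota$ on $V$. Along $V$, the derivative of $e_0$
agrees with $L$ on $E_n$ and on $E_l/E_n$, so it is homotopic to $L$. It is now
enough to define $e$ near $K$ by
$$
e(\tau_l(p,y))=\tau'_l(e_0(p),y),
$$
where $\tau'_l$ is the tube map of $N$. Since $Q_lf'e=Q_lf$, condition
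(\ref{layer}) holds.
\end{proof}

\begin{lem}[Uniqueness]\label{uniqueness}
Let $K\subset M_n$ be compact. Let $e$ be a map into $M$ which is framed along
$K$ and such that $e|_K$ is homotopic to the inclusion. Then $e$ agrees near $K$
with an element of $\mathcal G(M)$.
\end{lem}
\begin{proof}
Two homotopies on $K$ appear in the hypotheses. As their targets are absolute
neighborhood retracts, they exist on a compact $n$-manifold with boundary
$V\subset M_n$ containing $K$ in its interior. We take $V$ so small that
(\ref{layer}) holds near it.

Choose $j$ so large that $l:=n_j\geq 2n+2$ works in the definition of a framed
map, that $V\cup e(V)\subset K_j$, and that $A_j$ contains the homotopy from the
inclusion of $V$ to $e|_V$. Apply (A3) with $O=T_l$, and then retract $T_l$ onto
$M_l$. This shows that $e|_V$ is homotopic to the inclusion {\em inside $M_l$}.
Identify $T_l$ with an open subset of $M_l\times E^l$. By (\ref{layer}), near
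$V$ we have
$$
e(p,y)=(e_y(p),y).
$$

We claim that there is a compactly supported isotopy $\phi_t$ of $M_l$, starting
at the identity, with $\phi_1=e_0$ near $K$. By Whitney's theorem and extension
of isotopies we may assume that $e_0$ is the identity on $V$, since composing
with the end of an isotopy does not change the homotopy class of the derivative.
Along $V$ this derivative is then block triangular, with diagonal blocks $I$ and
$B:V\to GL_{l-n}(\R)$. The inclusion $GL_{l-n}(\R)\subset GL_l(\R)$ is
$(l-n-1)$-connected and $n\leq l-n-2$. Since the derivative is homotopic to $I$,
so is $B$. The claim now follows from the uniqueness of tubular neighborhoods
and another extension of isotopies.

Let $U$ be a small open neighborhood of $K$ in $M_l$, and $Y$ a small convex
open neighborhood of $0$ in $E^l$. On $U\times Y$, follow the path
$(\phi_t(p),y)$ by the path $(e_{ty}(p),y)$, and reparametrize smoothly. We get
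a path $\Phi_t$, $0\leq t\leq1$, from the inclusion to $e$. The map
$(t,w)\mapsto(t,\Phi_t(w))$ is a diffeomorphism onto an open subset $\Omega$ of
$[0,1]\times M_l\times E^l$, because its inverse is expressed by means of
$\phi_t^{-1}$ and $e^{-1}$. The velocity of the path is therefore a smooth
time-dependent vector field $v$ on $\Omega$, tangent to the factor $M_l$.

Take a smooth function $b$ on $[0,1]\times M_l$ which equals $1$ near the track
of $K$ and has compact support, with $\supp b\times\{0\}\subset\Omega$. Let $C$
be the projection of $\supp b$ on $M_l$. Take also a smooth function $c$ on
$E^l$, equal to $1$ near $0$, whose support is so small that
$\supp b\times\supp c\subset\Omega$ and $C\times\supp c$ is a confined subset of
$T_l$. The set $C\times\supp c$ is closed in $M$, because $C$ is compact and
$y=Q_lf$ is continuous on all of $M$.

For each fixed $y$, the field $bcv$ is a compactly supported field on $M_l$. By
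Fact \ref{calculus} it generates an isotopy, which extends by the identity to
$M$. Its time one map belongs to $\mathcal G(M)$ and agrees with $e$ near $K$.
\end{proof}

\medskip
\begin{center}
{\bf Proof of Proposition \ref{construction}}
\end{center}

\noindent Let $F:M\to N$ and $G:N\to M$ be homotopy inverses. By an
{\em $F$-embedding of $A_j$} we mean a diffeomorphism $h$ from an open
neighborhood of $A_j$ onto an open subset of $N$ such that
\begin{itemize}
\item[(i)] $h(A_j)$ is closed and confined;
\item[(ii)] for some $\gamma\in\mathcal G(N)$, the map $\gamma h$ is framed along
$K_j$, and is homotopic to $F$ on $K_j$.
\end{itemize}
We define $G$-embeddings of $A'_i$ in the same way.

Suppose that $h$ satisfies (i) and that $\alpha\in\mathcal G(M)$ is the identity
outside $A_j$. Then $h\alpha h^{-1}$ extends by the identity to an element
$h_*\alpha$ of $\mathcal G(N)$, and
\begin{equation}\label{conjugate}
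(h_*\alpha)\,h=h\,\alpha.
\end{equation}

\smallskip
\noindent{\bf Step 1.} {\em Every $A_j$ has an $F$-embedding for which one can
take $\gamma=\mathrm{id}$.}

Let $e$ be given by Lemma \ref{existence} for $K=K_j$. Restrict $e$ to an open
set $O\supset K_j$ on which (\ref{layer}) holds and such that $e(O)$ is
confined. Let $\alpha$ be given by (A3), and put $h=e\alpha$. Then $h=e$ near
$K_j$, so we only have to check that $h(A_j)$ is closed. The set $\alpha(A_j)$
is a closed subset of $A_{j+1}$. If $x_m\in\alpha(A_j)$ and $e(x_m)$ converges,
then $f(x_m)$ converges modulo $E_l$. By (A2), a subsequence of $(x_m)$
converges to a point of $\alpha(A_j)$, as required.

\smallskip
\noindent{\bf Step 2.} {\em Let $h$ be an $F$-embedding of $A_{j+1}$. For all
sufficiently large $i$ there is a $G$-embedding $h'$ of $A'_i$ such that $h'h$
is the identity on $A_j$.}

Let $\gamma$ be as in (ii). Take $i$ so large that $h(A_{j+1})\subset A'_i$,
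that $\gamma$ is the identity outside $A'_i$, and that
$\gamma h(K_{j+1})\subset K'_i$. The last condition can be met because
$\gamma h(K_{j+1})$ is a compact subset of a slice. Let $u$ be a $G$-embedding
of $A'_i$ as in Step 1, and put
$$
\psi=u\gamma h.
$$
This is a diffeomorphism from a neighborhood of $A_{j+1}$ onto an open subset of
$M$, and $\psi(A_{j+1})$ is closed and confined. It is framed along $K_{j+1}$.
On that set it is homotopic to $GF$, hence to the inclusion.

By Lemma \ref{uniqueness}, $\psi$ agrees with some $\delta\in\mathcal G(M)$ on a
neighborhood $O$ of $K_{j+1}\supset K_j$. By (A3), choose $\alpha$ which is the
identity outside $A_{j+1}$ and satisfies $\alpha(A_j)\subset O$. Using
(\ref{conjugate}) twice, we have on $A_j$
$$
(\psi_*\alpha)(u_*\gamma)\,u\,h=(\psi_*\alpha)\,\psi=\psi\,\alpha=\delta\,\alpha.
$$
So we may take $h'=\alpha^{-1}\delta^{-1}(\psi_*\alpha)(u_*\gamma)\,u$. This is
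a $G$-embedding of $A'_i$, being the composition of $u$ with an element of
$\mathcal G(M)$.

\smallskip
\noindent{\bf Step 3.} Start with Step 1, and then apply Step 2 alternately to
$F$ and to $G$. We obtain increasing sequences $(j_m)$ and $(i_m)$,
$F$-embeddings $h_m$ of $A_{j_m+1}$, and $G$-embeddings $h'_m$ of $A'_{i_m+1}$,
such that
\begin{align*}
h_m(A_{j_m})&\subset A'_{i_m}, & h'_mh_m&=\mathrm{id}\ \textrm{ on } A_{j_m},\\
h'_m(A'_{i_m})&\subset A_{j_{m+1}}, & h_{m+1}h'_m&=\mathrm{id}\ \textrm{ on } A'_{i_m}.
\end{align*}
On $A_{j_m}$ we then have $h_{m+1}=h_{m+1}h'_mh_m=h_m$. Similarly,
$h'_{m+1}=h'_m$ on $A'_{i_m}$. The interiors of these sets cover $M$ and $N$, so
the two sequences define smooth maps $M\to N$ and $N\to M$ which are inverse to
each other. \qed

\medskip

We must now show that the data required by Proposition \ref{construction} exist.
This is where the lack of an inverse function theorem has to be overcome.

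\begin{prop}\label{enough}
Every connected parallelizable manifold $M$ modeled on an admissible space has a
layer structure, together with sets $A_j$ and integers $n_j$ satisfying
{\em (A1)--(A3)}.
\end{prop}

We divide the proof into four lemmas. In all of them $M$ is connected, hence
second countable. The first one is a standard patching device.

\begin{lem}\label{gluing}
Let $\mathcal F$ be a sheaf of sets on $M$ having a section near every point.
Assume that, for any two sections $\sigma_0,\sigma_1$ over an open set $U$ and
any smooth $b:U\to[0,1]$, there is a section over $U$ which agrees with
$\sigma_t$ on the interior of $b^{-1}(t)$, for $t=0,1$. Then $\mathcal F$ has a
global section.
\end{lem}
\begin{proof}
Take closed sets $C_1,C_2,\dots$ whose interiors cover $M$, and sections
$\sigma_i$ over open sets $U_i\supset C_i$. Suppose that $\sigma$ is a section
over an open neighborhood $U$ of $D=C_1\cup\dots\cup C_{i-1}$. Choose a smooth
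$b:M\to[0,1]$ equal to $0$ near $D$ and to $1$ near $M\setminus U$. Use $\sigma$
on $\inte b^{-1}(0)$, use $\sigma_i$ on $U_i\cap\inte b^{-1}(1)$, and use the
interpolated section on $U\cap U_i$. This defines a section near $D\cup C_i$
which agrees with $\sigma$ near $D$. The lemma follows by induction.
\end{proof}

The next lemma provides a chart around each point $p$ which depends smoothly on
$p$.

\begin{lem}\label{moving charts}
If $M$ is parallelizable, there are an open neighborhood $\mathcal U$ of the
diagonal of $M\times M$ and a smooth map $\psi:\mathcal U\to E$ such that
$(p,x)\mapsto(p,\psi(p,x))$ is a local diffeomorphism.
\end{lem}
\begin{proof}
Let $\theta^0$ be a parallelization. Consider the sheaf on $M$ of the germs
$\psi$, at points $(p,p)$ of the diagonal, with the following properties: along
the diagonal $\psi(q,q)=0$ and $D_2\psi(q,q)=\theta^0_q$, and
$(q,x)\mapsto(q,\psi(q,x))$ is a local diffeomorphism. Over the domain of a
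chart $\chi$ a section is given by
$$
\psi(p,x)=\theta^0_p\,D\chi(p)^{-1}\big(\chi(x)-\chi(p)\big).
$$

Let $\psi_0,\psi_1$ be two sections over $U$. Then
$\psi_1(p,x)=\varphi(p,\psi_0(p,x))$ and
$\psi_0(p,x)=\tilde\varphi(p,\psi_1(p,x))$, where $\varphi(p,\cdot)$ and
$\tilde\varphi(p,\cdot)$ are mutually inverse germs which fix $0$ and have
derivative $I$ there. Both are jointly smooth. Given a smooth $b:U\to[0,1]$,
put
$$
\varphi_b(p,y)=\int_0^1D_2\varphi\big(p,t\,b(p)y\big)\,y\,dt .
$$
This is smooth. It equals $\varphi(p,b(p)y)/b(p)$ when $b(p)>0$, and it equals
$y$ when $b(p)=0$. These formulas show that $\tilde\varphi_b(p,\cdot)$ is the
inverse of $\varphi_b(p,\cdot)$. Therefore $\varphi_b(p,\psi_0(p,x))$ is a
section, which agrees with $\psi_0$ where $b=0$ and with $\psi_1$ where $b=1$.

By Lemma \ref{gluing} there is a global section. The diagonal is closed in the
metrizable space $M\times M$, so this section is represented by a map on a
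neighborhood of the diagonal \cite[II.3.3]{Go}. We shrink that neighborhood to
the open set where we have a local diffeomorphism.
\end{proof}

Say that a smooth map $g$ is {\em locally finite-dimensional} if near each point
it can be written as $\gamma\circ\kappa$, where $\kappa$ is a smooth map into an
open subset of some $\R^d$ and $\gamma$ is smooth on that set. This property is
preserved by composition with smooth maps on either side.

\begin{lem}\label{finite}
For every open neighborhood $\mathcal U$ of the diagonal there is a locally
finite-dimensional map $g:M\to M$ with $(g(x),x)\in\mathcal U$ for all $x$.
\end{lem}
\begin{proof}
Take a locally finite sequence of closed sets $S_i$, each contained in the
domain $U_i$ of a chart, and an open cover $(G_i)$ of $M$ with
$\overline{G_i}\subset\inte S_i$. Every open cover of a metrizable space is
refined by the unit balls of some compatible metric \cite[IX.9]{Du}. So we can
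choose a metric $\rho$ such that each unit ball $B$ lies in some $G_i$, meets
only finitely many $S_i$, and satisfies $B\times B\subset\mathcal U$.

Identify $U_i$ with an open subset of $E$, and cover it by convex open sets of
$\rho$-diameter less than $2^{-i-1}$. Take a locally finite smooth partition of
unity $(\lambda_m)$ on $U_i$ whose supports form a star refinement of this
cover. Choose $x_m\in\supp\lambda_m$ and put $a=\sum_m\lambda_mx_m$. Then $a$ is
locally finite-dimensional, and $x$ and $a(x)$ always lie in a common member of
the cover. Let $b:M\to[0,1]$ be smooth, equal to $1$ on $G_i$ and supported in
$S_i$. Define $g_i(x)=x+b(x)(a(x)-x)$ on $U_i$, and $g_i(x)=x$ elsewhere. This
map is locally finite-dimensional on $G_i$, and $\rho(g_i(x),x)<2^{-i-1}$.

Finally put $g=\lim_i g_i\circ\dots\circ g_1$. If $\rho(x,x_0)<1/2$, all the
successive images of $x$ stay in the unit ball around $x_0$. Only finitely many
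$g_i$ move points of this ball, and one of the $g_i$ is locally
finite-dimensional on all of it. Hence $g$ has the required properties.
\end{proof}

\begin{lem}\label{layer structure}
Every connected parallelizable manifold modeled on $E$ has a layer structure.
\end{lem}
\begin{proof}
Let $\psi$, $\mathcal U$ and $g$ be given by the two preceding lemmas, and
define
$$
f(x)=\psi(g(x),x),\qquad \theta^1_x=D_2\psi(g(x),x).
$$
By Lemma \ref{moving charts}, $\theta^1$ is a parallelization. Cover $M$ by a
locally finite family of closed sets $C_i$, each contained in an open set $U_i$
on which $g=\gamma_i\circ\kappa_i$, with $\kappa_i$ taking values in $\R^{d_i}$.
By the chain rule, on $U_i$ we have
$$
Df(x)=\big(I+a_i(x)\ell_i(x)\big)\theta^1_x,
$$
where $\ell_i(x)=D\kappa_i(x)(\theta^1_x)^{-1}:E\to\R^{d_i}$ and
$a_i(x):\R^{d_i}\to E$ are linear and depend smoothly on $x$.

Let $P$ be a continuous linear operator on $E$ with range in some $E_n$. Say
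that $P$ is {\em good at $x$} if the $d_i\times d_i$ matrix
$\ell_i(x)(I-P)a_i(x)$ has norm less than $1$ for every $i$ with $x\in C_i$.
Good operators exist at each $x$. Indeed, the ranges of the relevant $a_i(x)$
span a finite-dimensional space, and on it we can approximate the identity by
such operators, because $\bigcup_nE_n$ is dense. An operator which is good at
$x$ is good at all nearby points, and convex combinations of operators good at
$x$ are good at $x$. By a partition of unity we thus obtain a smooth family
$P(x)$, with ranges locally contained in some $E_n$, such that $P(x)$ is good at
$x$. Put
$$
\theta_x=\theta^1_x+(I-P(x))\big(Df(x)-\theta^1_x\big).
$$
Near a point of $C_i$ we have $\theta=(I+b_i\ell_i)\theta^1$ with
$b_i=(I-P)a_i$. The first factor has the smooth inverse
$I-b_i(I+\ell_ib_i)^{-1}\ell_i$, so $\theta$ is a parallelization. Moreover,
$Df-\theta=P\,(Df-\theta^1)$ locally takes its values in some $E_n$.

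It remains to find the charts. Fix $x_0\in C_i$. Write $P=P(x_0)$, with range in
$E_n$, and put $z_0=\kappa_i(x_0)$ and $\Psi(z,x)=\psi(\gamma_i(z),x)$. Near
$x_0$ define
$$
\chi(x)=f(x)+P\big(\Psi(z_0,x)-f(x)\big).
$$
Then $\chi-f$ takes values in $E_n$, and $D\chi(x_0)=\theta_{x_0}$. To see that
$\chi$ is a local diffeomorphism, consider
$$
H(z,x)=\Big(z-\kappa_i(x),\ \Psi(z,x)+P\big(\Psi(z_0,x)-\Psi(z,x)\big)\Big).
$$
By Lemma \ref{moving charts}, $(z,x)\mapsto(z,\Psi(z,x))$ is a chart of
$\R^{d_i}\times M$ around $(z_0,x_0)$. In this chart $H$ differs from the
identity by a map with values in $\R^{d_i}\times E_n$. We also have
$$
H(\kappa_i(x),x)=(0,\chi(x)).
$$
If $(\dot z,\dot x)$ is in the kernel of $DH(z_0,x_0)$, then
$\dot z=D\kappa_i(x_0)\dot x$, and so $D\chi(x_0)\dot x=0$. Thus $DH(z_0,x_0)$
is injective, and $H$ is a local diffeomorphism by Fact \ref{calculus}(1). The
preimage of $\{0\}\times E$ under $H$ is the graph of $\kappa_i$. Hence the
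second component of $H^{-1}(0,\cdot)$ is a smooth local inverse of $\chi$.
\end{proof}

\medskip
\begin{center}
{\bf Proof of Proposition \ref{enough}}
\end{center}

\noindent Take a layer structure $(f,\theta)$. On $O_n\setminus M_n$ consider
the vector field
$$
\xi_n(x)=\theta_x^{-1}\big(\pi_n(f(x))-f(x)\big).
$$
It satisfies $Df\,\xi_n\equiv-f$ modulo $E_n$. So, in the charts of the layer
structure, every smooth multiple $\lambda\xi_n$ has the form considered in Fact
\ref{calculus}(2). Along an integral curve of $\lambda\xi_n$ the class of $f$ in
$E/E_n$ stays on a ray, and for every $k$
\begin{equation}\label{decay}
\frac{d}{dt}\,d_{n,k}(f)=-\lambda\,d_{n,k}(f).
\end{equation}

\smallskip
\noindent{\bf The pieces.} Let $x_0\in O_m$, and identify a neighborhood of
$x_0$ in $O_m$ with an open subset of $E$ by a chart such that $\chi-f$ takes
values in $E_m$. Then $\theta_x^{-1}y-y$ is linear in $y$, is jointly continuous
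in $(x,y)$, and lies in the finite-dimensional space $E_m$. Therefore there are
$k$ and $r,C>0$ such that the ball $D=\{x:\|x-x_0\|_k\leq r\}$ lies in the
chart, is closed in $M$, and
$$
\|\theta_x^{-1}y\|_k\leq C\|y\|_k\quad\textrm{ for all } x\in D,\ y\in E.
$$
For $n\geq m$ and $x\in D$ we have $d_{n,k}(f(x))=d_{n,k}(x)$. So (\ref{approx})
gives $\|\xi_n(x)\|_k\leq 2C\,d_{n,k}(x)$. Together with (\ref{decay}), this
shows that
$$
\varphi_n(x)=\|x-x_0\|_k+2C\,d_{n,k}(x)
$$
does not increase along the integral curves of $\lambda\xi_n$ in $D$, whenever
$\lambda\geq0$.

For $0<t<1$ put $B(n,t)=\{x\in D:\varphi_n(x)\leq tr\}$. This is a closed subset
of the interior of $D$, and the above integral curves cannot leave it in forward
time. It increases with $n$, and $B(n,t)\subset\inte B(n,t')$ for $t<t'$.
Finally, $x_0\in\inte B(n,1/2)$ for large $n$, since $d_{n,k}(x_0)\to0$.

\smallskip
\noindent{\bf The sets $A_j$.} As $M$ is Lindel\"of, we can choose countably
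many such families $B_i(n,t)$, each defined for $n\geq m_i$, so that the
interiors of the sets $B_i(m_i,1/2)$ cover $M$. Take $n_1<n_2<\cdots$ with
$n_j\geq m_j$, and define
$$
A_j=\bigcup_{i\leq j}B_i\Big(n_j,\frac{j}{j+1}\Big).
$$
Condition (A1) is clear.

To check (A2) we may assume that the whole sequence lies in one ball $D$. In the
corresponding chart it converges modulo a finite-dimensional subspace $Y$, so it
is the sum of a convergent sequence and a sequence in $Y$. The latter is bounded
for $\|\cdot\|_k$. Since $\|\cdot\|_k$ is a norm, it has a convergent
subsequence. This proves (A2).

\smallskip
\noindent{\bf The compression.} Put $n=n_j$, and let $O$ be an open neighborhood
of $K_j$. There are $k$ and $\varepsilon>0$ such that
\begin{equation}\label{thin}
\{x\in A_j: d_{n,k}(f(x))\leq\varepsilon\}\subset O.
\end{equation}
Otherwise there would be a sequence in $A_j\setminus O$ along which $f$ tends to
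$0$ modulo $E_n$. By (A2) it would accumulate at a point of $K_j$, which is
impossible.

Write $u=d_{n,k}\circ f$. Choose a smooth $\lambda:M\to[0,\infty)$ whose support
is contained in $O_n\cap A_{j+1}\cap\{u\geq\varepsilon/2\}$, and such that
$\lambda\geq u/\varepsilon$ on the closed set $A_j\cap\{u\geq\varepsilon\}$.
Extended by zero, $\lambda\xi_n$ is a smooth vector field on $M$. A nonconstant
integral curve through a point $x$ stays in
$$
A_{j+1}\cap f^{-1}\big(E_n+\R f(x)\big),
$$
and this set is compact by (A2). So the field is complete. Let $\alpha$ be its
time one map. It is a diffeomorphism homotopic to the identity, and it is the
identity near $K_j$ and outside $A_{j+1}$.

An integral curve starting in $A_j$ stays in $A_j$ in forward time, and $u$ does
not increase along it. As long as $u\geq\varepsilon$, (\ref{decay}) gives
$(1/u)'=\lambda/u\geq1/\varepsilon$. Hence $u\leq\varepsilon$ at time $1$. By
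(\ref{thin}) we conclude that $\alpha(A_j)\subset O$, which proves (A3). \qed

\medskip

The last ingredient is a substitute for Kuiper's theorem. We use Wong's
coordinate switching \cite{Wo} to contract the linear group, in the spirit of
Dixmier and Douady \cite{DD}. In $\ell_2$ an infinite sequence of switchings is
only strongly continuous at its end. In $s$ it is smooth, for a reason similar
to the one behind the splicings of \cite{HWZ}.

\begin{prop}\label{parallel}
Every manifold modeled on $s$ is parallelizable.
\end{prop}
\begin{proof}
We may assume that the manifold is connected. Two local parallelizations differ
by a family $A(p)$ of automorphisms of $s$ such that $A(p)y$ and $A(p)^{-1}y$
are smooth in $(p,y)$. By Lemma \ref{gluing}, it suffices to join any such
family to the identity by families $A_t(p)$, $0\leq t\leq 1$, such that
$A_t(p)y$ and $A_t(p)^{-1}y$ are smooth in $(t,p,y)$. The required interpolation
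is then given by $A_{b(p)}(p)$.

Let $|\cdot|_k$ be the usual norms of $s$. By enumerating
$\mathbb N\times\mathbb N$ diagonally, we identify $s$ with the space of
sequences $x=(x_1,x_2,\dots)$ of elements of $s$ for which all the norms
$\|x\|_k=\sum_nn^k|x_n|_k$ are finite. For $n\geq1$ define an isomorphism
$S_n:s\times s\to s$ by
$$
S_n(x,z)=(x_1,\dots,x_n,(-1)^nz,x_{n+1},x_{n+2},\dots).
$$
One passes from $S_n$ to $S_{n+1}$ by rotating the entries $n+1$ and $n+2$
through a right angle. For $r\in[n,n+1]$, let $S_r$ be obtained by rotating them
through the angle $\omega(r-n)$. Here $\omega$ is a fixed smooth function going
from $0$ to $\pi/2$, and constant near $0$ and near $1$. Write
$$
S_r(x,z)=I_rx+J_rz,\qquad S_r^{-1}y=(U_ry,Z_ry).
$$

For $r\in[n,n+1]$, the vectors $I_ry-y$, $U_ry-y$ and $Z_ry$ depend only on the
entries $y_j$ with $j>n$. Their $k$-th norms, and those of each of their
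derivatives in $r$, are at most a constant times
$$
\sum_{j>n}j^k|y_j|_k\leq n^{-q}\|y\|_{k+q}\qquad (q=1,2,\dots).
$$
Put $r=1/t$ with $0<t\leq1$. It follows that these three vectors, extended by
$0$ for $t\leq0$, are smooth functions of $(t,y)$. On the other hand, $J_{1/t}$
and each of its derivatives in $t$ grow at most like a power of $1/t$, as
operators from $|\cdot|_k$ to $\|\cdot\|_k$.

Now consider
\begin{align*}
S_r(A\oplus I)S_r^{-1}&=I+I_r(A-I)U_r,\\
S_r(I\oplus A)S_r^{-1}&=I+J_r(A-I)Z_r .
\end{align*}
The first family is a composition of maps which are smooth up to $t=0$, and its
value there is $A$. In the second one, $(A(p)-I)Z_{1/t}y$ is smooth and vanishes
for $t\leq0$. By Taylor's formula, all its derivatives are locally $O(t^q)$ in
every norm, for every $q$. This absorbs the growth of $J_{1/t}$, so the second
family is also smooth up to $t=0$, with value $I$. The inverses of both families
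are given by the same formulas with $A^{-1}$ in place of $A$.

Finally, at $t=1$ the operators $A\oplus I$ and $I\oplus A$ are joined by
conjugating with the rotations of $s\times s$. Concatenating the three paths,
after smooth reparametrizations, we obtain $A_t$.
\end{proof}

\medskip
\begin{center}
{\bf Proof of Theorems \ref{main} and \ref{general}}
\end{center}

\noindent A homotopy equivalence matches the components of $M$ with those of
$N$, so we may assume that both manifolds are connected. Theorem \ref{general}
then follows from Propositions \ref{enough} and \ref{construction}. Since $s$ is
admissible, Theorem \ref{main} follows from Theorem \ref{general} and
Proposition \ref{parallel}. \qed

\medskip
\begin{center}
{\bf Proof of Corollaries \ref{negligible} and \ref{mappings}}
\end{center}

\noindent In Corollary \ref{negligible}, $M$ and all its open subsets are
parallelizable. By the Anderson--Kadec theorem $E$ is homeomorphic to $\ell_2$,
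and by Henderson's theorem \cite{He} every separable $\ell_2$-manifold is
homeomorphic to an open subset of $\ell_2$. So $M$ is homeomorphic to an open
subset of $E$, and (1) follows from Theorem \ref{general}. The same theorem
gives the equivalence in (2). If $K$ is closed and $\sigma$-compact, then
$M\setminus K$ is homeomorphic to $M$ by \cite{AHW}, which gives the last
assertion.

The space $C^\infty(\Sigma,W)$ is a separable metrizable manifold, modeled on
spaces of smooth sections of vector bundles of positive rank over $\Sigma$
\cite{Ha, KM}. Each of these spaces is isomorphic to $s$, as one sees by
expanding in eigensections of a Laplacian and using Weyl's law. So Theorem
\ref{main} and Corollary \ref{negligible} apply. The group
$\operatorname{Diff}(S^3)$ is open in $C^\infty(S^3,S^3)$, and it is homotopy
equivalent to $O(4)$ by Hatcher's theorem \cite{Hat}. Since $O(4)\times s$ is
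also modeled on $s$, the two manifolds are diffeomorphic. \qed

\end{document}
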